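\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{Pinched homoclinic classes are hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a homoclinic class of a $C^{1+\alpha}$ diffeomorphism, in any dimension, is uniformly hyperbolic as soon as its Lyapunov exponents satisfy an explicit pinching condition. No invariant splitting is assumed. The pinching constant is optimal, and for $C^2$ surface maps with unit Jacobian it is $3/4$. It follows that a volume-preserving $C^{1+\alpha}$ diffeomorphism with the same nonzero exponents for all ergodic measures is Anosov. In class $C^1$ this is false: we construct an area-preserving counterexample on the $2$-torus. Together, these results settle a question of Bochi.
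\end{abstract}

\maketitle

\section{Introduction}

\subsection{From exponents to uniform hyperbolicity}

The Lyapunov exponents of a uniformly hyperbolic set stay away from zero. The converse holds when a suitable continuous invariant splitting is given in advance \cite{AAS,Cao}. In general it fails, because a tangency between stable and unstable manifolds can be invisible to every invariant measure \cite{CLR,Gogolev}.

One may try to rescue the converse by asking that the exponents depend little on the measure. DeWitt and Gogolev \cite{DWG}, and Guysinsky \cite{Guy}, proved that a H\"older linear cocycle over a uniformly hyperbolic base has a dominated splitting if its exponents are distinct and constant; in \cite{DWG} they need only be nearly constant. Such hypotheses are central to the rigidity theory of Anosov maps \cite{DWG,KS,Wang}. These results cannot decide whether a given diffeomorphism is hyperbolic, since hyperbolicity of the base is assumed.

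Bochi \cite{Bochi} showed that the theorem of DeWitt--Gogolev and Guysinsky fails for continuous cocycles. He called a cocycle \emph{monochromatic} if its exponents do not depend on the ergodic measure, and asked whether the derivative of a $C^1$ diffeomorphism can be monochromatic on a non-hyperbolic homoclinic class \cite[Question~5.5]{Bochi}. This does not happen for $C^1$-generic diffeomorphisms \cite{CCGWY}.

We show that the answer is yes in class $C^1$, and no in class $C^{1+\alpha}$ for every $\alpha>0$. The negative answer is a special case of a sharp criterion for uniform hyperbolicity that involves only Lyapunov exponents.

\subsection{Setting and terminology}

Let $M$ be a closed connected Riemannian manifold of dimension $d$. For $0<\alpha\le1$, a diffeomorphism is $C^{1+\alpha}$ if its derivative is $\alpha$-H\"older. Thus $C^2$ maps belong to the case $\alpha=1$. The \emph{homoclinic class} of a hyperbolic periodic orbit is the closure of the set of transverse intersections of its stable and unstable manifolds.

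An ergodic probability measure $\mu$ has Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. We write
\[
\Sigma^+_j(\mu)\coloneqq\lambda_1+\dots+\lambda_j,\qquad
\Sigma^-_j(\mu)\coloneqq-(\lambda_d+\dots+\lambda_{d-j+1}),\qquad \Sigma_0^\pm\coloneqq0 .
\]
A compact invariant set is \emph{monochromatic} if all its ergodic measures have the same exponents.

\begin{definition}\label{d.pinched}
A compact invariant set is \emph{$\alpha$-pinched} if there are an integer $0<k<d$ and numbers $U,S\in\R$, $a,b>0$, $\omega^u,\omega^s\ge0$ such that
\begin{equation}\label{e.pinch}
\frac{\omega^u}{a}+\frac{\omega^s}{b}<\frac{\alpha}{1+\alpha}
\end{equation}
and every ergodic measure on the set satisfies
\begin{gather}
\label{e.upper}
\Sigma^+_k\le U,\qquad \Sigma^+_{k-1}\le U-a,\qquad \Sigma^-_{d-k}\le S,\qquad \Sigma^-_{d-k-1}\le S-b,\\
\label{e.lower}
\Sigma^+_k\ge U-\omega^u,\qquad \Sigma^-_{d-k}\ge S-\omega^s .
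\end{gather}
\end{definition}

These inequalities imply $\lambda_k\ge a-\omega^u>0$ and $\lambda_{k+1}\le\omega^s-b<0$. Conversely, if $\inf\lambda_k>0>\sup\lambda_{k+1}$, one may take $a=\inf\lambda_k$ and $b=\inf|\lambda_{k+1}|$, and let $\omega^u$, $\omega^s$ be the oscillations of $\Sigma_k^+$, $\Sigma^-_{d-k}$. So only two \emph{sums} of exponents need to be nearly constant. On a surface, a set with $\lambda_1>0>\lambda_2$ for all measures is $\alpha$-pinched exactly when
\begin{equation}\label{e.surface}
\frac{\inf\lambda_1}{\sup\lambda_1}+\frac{\inf|\lambda_2|}{\sup|\lambda_2|}>\frac{2+\alpha}{1+\alpha}.
\end{equation}

\subsection{The main results}

\begin{theorem}\label{t.main}
Every $\alpha$-pinched homoclinic class of a $C^{1+\alpha}$ diffeomorphism is uniformly hyperbolic. In particular, so is every monochromatic homoclinic class.
\end{theorem}

Condition \eqref{e.pinch} cannot be relaxed, not even to a non-strict inequality:

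\begin{theorem}\label{t.sharp}
For each $0<\alpha\le1$ there is a $C^{1+\alpha}$ diffeomorphism of the $2$-sphere, of class $C^\infty$ if $\alpha=1$, with a non-hyperbolic homoclinic class on which
\[
\lambda_2=-\lambda_1\qquad\text{and}\qquad \frac{\inf\lambda_1}{\sup\lambda_1}=\frac{2+\alpha}{2+2\alpha}.
\]
\end{theorem}

For conservative maps, Theorem~\ref{t.main} has global consequences.

\begin{corollary}\label{c.Anosov}
Let $f$ be a volume-preserving $C^{1+\alpha}$ diffeomorphism of $M$. If $M$ is $\alpha$-pinched, for instance if all ergodic measures have the same nonzero exponents, then $f$ is Anosov.
\end{corollary}

On surfaces, it is enough to inspect the periodic saddles.

\begin{corollary}\label{c.surface}
Let $f$ be an area-preserving $C^{1+\alpha}$ diffeomorphism of a closed connected surface. Suppose that the positive exponents of its periodic saddles lie in an interval $[\lambda_-,\lambda_+]$ with $\lambda_->\frac{2+\alpha}{2+2\alpha}\lambda_+>0$. Then:
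\begin{enumerate}
\item every homoclinic class is uniformly hyperbolic;
\item if the area has positive entropy, then $f$ is Anosov;
\item if in addition $\lambda_-=\lambda_+$ and $f$ is $C^\infty$, then $f$ is $C^\infty$-conjugate to a linear automorphism of $\T^2$.
\end{enumerate}
\end{corollary}

The constant $\frac{2+\alpha}{2+2\alpha}$ equals $3/4$ for $\alpha=1$ and tends to $1$ as $\alpha\to0$. In class $C^1$, the exponents cannot detect uniform hyperbolicity at all:

\begin{theorem}\label{t.C1}
Let $f_0$ be a $C^\infty$ diffeomorphism of $\T^2$. Let $\Lambda$ be an infinite hyperbolic homoclinic class of a saddle $p$, which contains every homoclinic point of the orbit of $p$. Then there is an area-preserving homeomorphism $h$ such that $f\coloneqq hf_0h^{-1}$ is a $C^1$ diffeomorphism and:
\begin{enumerate}
\item $h(\Lambda)$ is the homoclinic class of the saddle $h(p)$, and it is not uniformly hyperbolic;
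\item for every ergodic measure $\mu$ on $\Lambda$, the Lyapunov exponents of $(f,h_*\mu)$ and $(f_0,\mu)$ coincide.
\end{enumerate}
\end{theorem}

If $f_0$ is a linear Anosov map, then $f$ preserves area and is not Anosov, while the whole torus is a monochromatic homoclinic class. This answers Bochi's question. The same construction answers \cite[Question~5.4]{Bochi}; see Remark~\ref{r.shift}.

\subsection{Sources of the method}

Closing up a bad piece of orbit to obtain a periodic orbit with the wrong exponent is the idea behind \cite{DWG}. There the base provides shadowing. Here shadowing has to be extracted from the exponents, and doing so without loss is the main point.

We rely on Pliss times, which were used to obtain uniform Pesin sets in \cite{CP,BCS2}, and on shadowing arguments in the tradition of Katok \cite{Katok} and Liao--Gan \cite{Gan}. Unlike the Liao--Gan lemma, ours does not assume domination. The example in Theorem~\ref{t.sharp} is a variant of the horseshoes with internal tangencies of \cite{CLR}.

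For Theorem~\ref{t.C1}, we take from \cite{Bochi} the idea of repairing exponents by a cohomological correction, but we do not need Walters cocycles. Perturbation by conjugacies and realization of paths of matrices are known $C^1$ techniques; see \cite{BCW,Gourmelon}.

\medskip
\noindent\textbf{Notation:} For a sequence $(u_j)$ we write $u[m,n]\coloneqq u_m+\dots+u_{n-1}$ and $\Delta u_j\coloneqq u_{j+1}-u_j$. For a cocycle $\cA$ we write $\cA^{(n)}$ for its $n$-step product.

\section{Scheme of the proof}

\subsection{A finite-time criterion}

The following statement is proved in Section~\ref{s.excursions}.

\begin{theorem}\label{t.finite}
Let $g$ be a $C^{1+\alpha}$ diffeomorphism with a hyperbolic fixed point $p$ of unstable dimension $0<k<d$, and let $H$ be its homoclinic class. Let $U,S\in\R$, $a,b>0$ and $\omega^u,\omega^s\ge0$ satisfy \eqref{e.pinch}. Assume that at every point of $H$,
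\begin{gather}
\label{e.plus}
\|{\wedge}^kDg\|\le e^{U},\qquad \|{\wedge}^{k-1}Dg\|\le e^{U-a},\\
\label{e.minus}
\|{\wedge}^{d-k}Dg^{-1}\|\le e^{S},\qquad \|{\wedge}^{d-k-1}Dg^{-1}\|\le e^{S-b},\\
\label{e.det}
-a\le\log|\det Dg|-(U-S)\le b .
\end{gather}
Assume also that \eqref{e.lower} holds for every hyperbolic periodic orbit in $H$ of unstable dimension $k$. Then $H$ is uniformly hyperbolic.
\end{theorem}

\subsection{Proof of the hyperbolicity results}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $H$ be an $\alpha$-pinched homoclinic class of a periodic point $p$ of $f$. Then $p$ has unstable dimension $k$. Increase $U,S,\omega^u,\omega^s$ by the same small amount, so that \eqref{e.pinch} persists and the inequalities \eqref{e.upper} become strict, uniformly in the measure. Since $\sum\lambda_i=\Sigma^+_k-\Sigma^-_{d-k}$, every ergodic measure on $H$ satisfies
\begin{equation}\label{e.jac}
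-a<-\omega^u\le\sum\lambda_i-(U-S)\le\omega^s<b .
\end{equation}

Recall the semi-uniform subadditive ergodic theorem \cite[Theorem~A.3]{Morris}: for a subadditive sequence $(\varphi_n)$ of continuous functions on a compact invariant set, $\frac1n\max\varphi_n$ converges to the supremum of $\lim\frac1n\int\varphi_n\,d\mu$ over ergodic $\mu$. Hence, for a large multiple $N$ of the period of $p$, the map $g\coloneqq f^N$ satisfies \eqref{e.plus}--\eqref{e.det} on $H$, with all six constants multiplied by $N$.

By Theorem~\ref{t.finite}, the homoclinic class $H_0$ of $p$ for $g$ is hyperbolic. By the inclination lemma, $H=\bigcup_{i=0}^{N-1}f^i(H_0)$. So $H$ is hyperbolic.

A monochromatic class of a saddle is pinched, with $\omega^u=\omega^s=0$. The class of a sink or a source is a single orbit.
\end{proof}

For the corollaries we use three known facts about $C^{1+\alpha}$ diffeomorphisms.
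\begin{itemize}
\item[(F1)] An ergodic measure without zero exponents is supported in a homoclinic class (\cite{Katok}; see \cite[\S2]{BCS1}).
\item[(F2)] The exponents of such a measure are limits of exponents of hyperbolic periodic orbits \cite{WS}.
\item[(F3)] If volume is preserved, a compact hyperbolic set of positive volume is the whole of $M$ \cite{BV,Xia}.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{c.Anosov}]
By (F1) and ergodic decomposition, almost every point lies in a homoclinic class. There are countably many classes, so one of them has positive volume. It is hyperbolic by Theorem~\ref{t.main}, and (F3) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.surface}]
Put $k=1$, $U=S=a=b=\lambda_+$ and $\omega^u=\omega^s=\lambda_+-\lambda_-$. Then \eqref{e.pinch} holds. By (F2), \eqref{e.upper} holds for all ergodic measures, and by hypothesis \eqref{e.lower} holds for saddles. In the proof of Theorem~\ref{t.main}, condition \eqref{e.lower} for other measures served only to obtain \eqref{e.jac}. Here \eqref{e.jac} is automatic, since $\sum\lambda_i=0=U-S$. This proves (1).

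If the area has positive entropy, then by Ruelle's inequality the exponents are nonzero on a set of positive area. As in the previous proof, (2) follows.

In case (3), $f$ is an Anosov diffeomorphism of a surface, so by the Franks--Newhouse theorem it is topologically conjugate to an automorphism $L$ of $\T^2$. Every ergodic measure has top exponent $\lambda_+$. Pesin's formula and Ruelle's inequality give $\lambda_+=h_{\mathrm{top}}(f)=h_{\mathrm{top}}(L)$. So corresponding periodic orbits of $f$ and $L$ have the same exponents. By the theorem of de la Llave, Marco and Moriy\'on \cite{dlL}, the conjugacy is $C^\infty$.
\end{proof}

\subsection{Closing an angle by conjugacy}

We identify the tangent spaces of $\T^2$ with $\R^2$. The next result, proved in Section~\ref{s.angle}, says that a small angle can be made as small as we please, at a $C^1$ cost comparable to its initial size and without leaving the smooth conjugacy class.

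\begin{theorem}\label{t.angle}
Let $f$ be a $C^\infty$ diffeomorphism of $\T^2$. Let $x$ be a non-periodic point of a hyperbolic set, at which the lines $E^u$ and $E^s$ make an angle $\theta\in(0,\frac\pi2]$. Fix $0<\tau<\theta$, $\eta>0$, and an open set $V$ containing the orbit of $x$. Then there is an area-preserving $C^\infty$ diffeomorphism $\phi$, supported in $V$, fixing $x$ and moving points by less than $\eta$, such that $g\coloneqq\phi f\phi^{-1}$ has the following properties.
\begin{enumerate}
\item The hyperbolic splitting of $g$ has angle $\tau$ at $x$.
\item For each $z\in\T^2$ there is a rotation $R(z)$ of angle at most $\theta$ with
\[
\|Dg(\phi z)-R(z)Df(z)\|<\eta ,
\]
and $R(z)=\Id$ unless $d(fz,x)<\eta$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{t.C1}}

List the periodic orbits in $\Lambda$ and the closures of the homoclinic orbits of $p$ as $K_1,K_2,\dots$. Each is a countable compact set, hence nowhere dense in the perfect set $\Lambda$.

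We construct area-preserving $C^\infty$ diffeomorphisms $h_n$, numbers $\tau_n$, and homoclinic points $z_n\in\Lambda$, starting from $h_0=\Id$ and $\tau_0=1$. We write
\[
f_n\coloneqq h_nf_0h_n^{-1},\qquad \cA_n\coloneqq Df_n\circ h_n,\qquad K\coloneqq\|Df_0\|_\infty+2 ,
\]
and regard $\cA_n$ as a cocycle over $f_0$. For $n\ge1$, the splitting of $f_n$ will have angle $\tau_n$ at $h_n(z_n)$.

\smallskip\noindent\emph{Step $n$.}
Let $F_n$ be the union of $K_1,\dots,K_n$ and of the orbit closures of $z_1,\dots,z_{n-1}$. Choose a homoclinic point $z_n\notin F_n$ such that the angle $\theta$ of $f_{n-1}$ at $x\coloneqq h_{n-1}(z_n)$ is less than $2\tau_{n-1}$. For $n=1$ any such point will do. For $n>1$, take it close to $z_{n-1}$.

By hyperbolicity there is $C_n$ such that $\|Df_{n-1}^j\|\le C_n\|Df_{n-1}^j|_{E^u}\|$ on $h_{n-1}(\Lambda)$ for all $j\ge0$. Choose $N=N_n$ so large that $C_n^2+2\le e^{N/n}$ and
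\[
J_n(z)\coloneqq\|Df_{n-1}^{N}(h_{n-1}z)|_{E^u}\|\ge1\quad\text{for all }z\in\Lambda .
\]
Then choose $0<\tau_n<\min\{\theta,\tau_{n-1}/2\}$ with
\begin{equation}\label{e.tau}
(4K+2)\,NK^{N}\tau_n\le1 .
\end{equation}

Apply Theorem~\ref{t.angle} to $f_{n-1}$ and $x$, with $\tau=\tau_n$ and $V=\T^2\setminus h_{n-1}(F_n)$, and let $h_n\coloneqq\phi\circ h_{n-1}$. We take $\eta\le\tau_{n-1}$ so small that $h_n^{\pm1}$ is uniformly $2^{-n}$-close to $h_{n-1}^{\pm1}$, and
\begin{equation}\label{e.oneR}
\|\cA_n^{(N)}(z)\|\le C_n^2J_n(z)+1\quad\text{for all }z\in\Lambda .
\end{equation}
The last requirement can be met because $x$ is not periodic. Indeed, for small $\eta$, at most one nontrivial rotation $R(\cdot)$ occurs along any $N$ consecutive iterates. With one rotation inserted, the product of derivatives of $f_{n-1}$ has norm at most $C_n^2J_n(z)$, and the remaining error tends to $0$ with $\eta$.

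\smallskip\noindent\emph{The limit.}
The maps $h_n^{\pm1}$ converge uniformly, so $h\coloneqq\lim h_n$ is an area-preserving homeomorphism. Since $\sum\tau_n\le2$, we have $\|\cA_n\|\le K$, and $\|\cA_n-\cA_{n-1}\|\le(2K+1)\tau_{n-1}$. So $\cA_n$ converges uniformly to a cocycle $\cA$, with
\begin{equation}\label{e.tail}
\|\cA-\cA_n\|\le(4K+2)\tau_n .
\end{equation}
Thus $f_n\to f\coloneqq hf_0h^{-1}$ and $Df_n\to\cA\circ h^{-1}$ uniformly. Moreover $\det\cA=\det Df_0$, because each $h_n$ preserves area. Hence $f$ is a $C^1$ diffeomorphism with $Df\circ h=\cA$.

On $F_n$ we have $h=h_{n-1}$ and $\cA=\cA_{n-1}$. So $h(F_n)$ is a hyperbolic set for $f$, with the same splitting as for $f_{n-1}$. Therefore the periodic orbits in $\Lambda$ keep their exponents, and all homoclinic points of $h(p)$ are transverse. These points are the images of the homoclinic points of $p$, so their closure is $h(\Lambda)$. The angle at $h(z_n)$ is $\tau_n$, which tends to $0$. This proves (1).

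\smallskip\noindent\emph{The exponents.}
Let $\mu$ be an ergodic measure on $\Lambda$. Denote by $\lambda(\mu)$ and $\lambda'(\mu)$ the top exponents of the cocycles $Df_0$ and $\cA$. By \eqref{e.tau}--\eqref{e.tail},
\[
\|\cA^{(N_n)}\|\le C_n^2J_n+2\le e^{N_n/n}J_n\quad\text{on }\Lambda .
\]
Since $f_{n-1}$ is smoothly conjugate to $f_0$, we have $\int\log J_n\,d\mu=N_n\lambda(\mu)$. By subadditivity, $\lambda'(\mu)\le\lambda(\mu)+1/n$ for every $n$.

On the other hand, $\mu$ is a weak limit of periodic measures in $\Lambda$, and on those $\lambda'=\lambda$. The function $\lambda$ is continuous and $\lambda'$ is upper semicontinuous, so $\lambda'(\mu)\ge\lambda(\mu)$. The top exponents therefore agree. The determinants agree too, and (2) follows. \qed

\section{Bounding the excursions}\label{s.excursions}

\subsection{Summary}

This section proves Theorem~\ref{t.finite}. A transverse homoclinic orbit carries a splitting, although with no uniform bounds. We record by how much its stable and unstable Jacobians fall short of the extreme values allowed by \eqref{e.plus} and \eqref{e.minus}. A time is \emph{good} if these deficits accumulate slowly enough, as seen from that time, and the angle is not small.

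There are two estimates for the total deficit between two good times. The orbit can be closed up, so by \eqref{e.lower} the deficit is small (Lemma~\ref{l.closing}). If there is no good time in between, the deficit is large (Lemmas~\ref{l.Pliss} and \ref{l.isolated}). For long intervals the estimates are incompatible, so good times occur with bounded gaps. The optimal constant comes from the choice of shadowing boxes in Lemma~\ref{l.boxes}.

\medskip
\noindent\textbf{Conventions for this section:} An \emph{orbit} $(x_j)_{j\in\Z}$ means a transverse homoclinic orbit of $p$, or the constant orbit $p$. No constant depends on the orbit. The hypotheses are symmetric under the replacement of $g$ by $g^{-1}$, which exchanges $(U,a,\omega^u,k)$ and $(S,b,\omega^s,d-k)$.

\subsection{Deficits and angles}

Let $E_j^u$ and $E_j^s$ be the tangent spaces to $W^u(p)$ and $W^s(p)$ at $x_j$. Let $J_j^u$ and $J^s_j$ be the Jacobians of $Dg$ on them. Define the \emph{deficits}
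\[
u_j\coloneqq U-\log J^u_j,\qquad s_j\coloneqq S+\log J^s_j .
\]
They are uniformly bounded, and nonnegative by \eqref{e.plus} and \eqref{e.minus}.

Let $e^{-\Theta_j}$ be the product of the sines of the principal angles between $E_j^u$ and $E^s_j$. Equivalently, it is the norm of the wedge product of unit multivectors representing these spaces. The projections associated with the splitting have norm at most $e^{\Theta_j}$, and the smallest angle has sine at most $e^{-\Theta_j/d}$.

\begin{lemma}\label{l.basic}
For every $j$,
\begin{gather}
\label{e.norms}
\|(Dg|_{E^u_j})^{-1}\|\le e^{u_j-a},\qquad \|Dg|_{E^s_j}\|\le e^{s_j-b},\\
\label{e.angle1}
-u_j\le\Delta\Theta_j\le s_j,\\
\label{e.angle2}
s_j-u_j-b\le\Delta\Theta_j\le s_j-u_j+a .
\end{gather}
\end{lemma}

\begin{proof}
The smallest singular value of $Dg|_{E_j^u}$ is at least $J^u_j/\|{\wedge}^{k-1}Dg\|\ge e^{a-u_j}$. This and the symmetric bound give \eqref{e.norms}. Next,
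\[
\Delta\Theta_j=\log J^u_j+\log J^s_j-\log|\det Dg|=s_j-u_j+U-S-\log|\det Dg| ,
\]
so \eqref{e.angle2} follows from \eqref{e.det}.

The product of the $d-k$ smallest singular values of $Dg$ is at most $J^s_j$, so $|\det Dg|\le e^UJ^s_j$. This gives $\Delta\Theta_j\ge-u_j$. Symmetrically, $|\det Dg|\ge e^{-S}J_j^u$, which gives $\Delta\Theta_j\le s_j$.
\end{proof}

\subsection{Good times}

Choose $0<a_0<a$ and $0<b_0<b$, and put
\[
\sigma^u\coloneqq\frac{\alpha a_0}{1+\alpha},\qquad \sigma^s\coloneqq\frac{\alpha b_0}{1+\alpha},\qquad
c\coloneqq\min\Big\{a-a_0,\ b-b_0,\ \frac{a_0}2,\ \frac{b_0}2\Big\}.
\]
By \eqref{e.pinch}, we can take $a_0,b_0$ so close to $a,b$, and then $0<\eta\le(1-e^{-c})/4$ so small, that
\begin{equation}\label{e.gamma}
\gamma\coloneqq1-\frac{\omega^u+d\eta}{\sigma^u}-\frac{\omega^s+d\eta}{\sigma^s}>0 .
\end{equation}
Fix an integer $T>2/\gamma$.

We say that a time $j$ is \emph{$u$-good} if $u[i,j]\le\sigma^u(j-i)$ for all $i\le j$. It is \emph{$s$-good} if $s[j,i]\le\sigma^s(i-j)$ for all $i\ge j$. The next lemma is a form of Pliss' lemma.

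\begin{lemma}\label{l.Pliss}
Let $m<n$. If both are $u$-good, then $(m,n]$ contains at least $n-m-u[m,n]/\sigma^u$ times that are $u$-good. If both are $s$-good, then $[m,n)$ contains at least $n-m-s[m,n]/\sigma^s$ times that are $s$-good.
\end{lemma}

\begin{proof}
Let $\Phi$ be a sequence with $\Delta\Phi_j=u_j-\sigma^u$. A time is $u$-good exactly when $\Phi$ attains there its minimum over the past. Since $\Delta\Phi_j\ge-\sigma^u$, the value of $\Phi$ drops by at most $\sigma^u$ from one $u$-good time to the next. The total drop from $m$ to $n$ is $\sigma^u(n-m)-u[m,n]$. The second statement is symmetric.
\end{proof}

A point of near tangency can be both $u$-good and $s$-good. Such times, however, are sparse.

\begin{lemma}\label{l.isolated}
There is $\Theta_*$, larger than the value of $\Theta$ at $p$, with the following property. If $j$ is $s$-good and $\Theta_j>\Theta_*$, then none of $j+1,\dots,j+T$ is $u$-good.
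\end{lemma}

\begin{proof}
Some unit vector $v\in E^u_j$ is within distance $e^{-\Theta_*/d}$ of a vector of $E^s_j$ of norm at most $1$. Let $1\le t\le T$. By \eqref{e.norms},
\[
e^{at-u[j,j+t]}\le|Dg^tv|\le e^{-(b-\sigma^s)t}+\|Dg\|_\infty^t\,e^{-\Theta_*/d}.
\]
If $\Theta_*$ is large, the right-hand side is less than $1$. Then $u[j,j+t]>at>\sigma^ut$.
\end{proof}

Call a time $j$, and the point $x_j$, \emph{good} if $j$ is $u$-good and $s$-good and $\Theta_j\le\Theta_*$. A \emph{good segment} is a piece of orbit $x_m,\dots,x_n$, with $m<n$, whose endpoints are good.

By \eqref{e.lower}, the deficits at $p$ are at most $\omega^u<\sigma^u$ and $\omega^s<\sigma^s$. So $p$ is good. Along any orbit, the splitting converges to that of $p$ as $j\to\pm\infty$, by the inclination lemma. Hence, on each orbit, all times with $|j|$ large enough are good.

\subsection{Shadowing boxes}

We attach to each point of a good segment a box whose unstable and stable sides are proportional to $e^{-P_j}$ and $e^{-Q_j}$. Condition \eqref{e.expand} below makes $Dg$ hyperbolic relative to the boxes. Condition \eqref{e.shape} makes the nonlinear terms negligible.

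\begin{lemma}\label{l.boxes}
For every good segment $x_0,\dots,x_n$ there are numbers $P_j,Q_j\ge0$, vanishing for $j=0$ and $j=n$, with uniformly bounded increments, such that
\begin{gather}
\label{e.expand}
\Delta P_j\ge u_j-a+c,\qquad \Delta Q_j\le b-s_j-c,\\
\label{e.shape}
(1+\alpha)\min\{P_j,Q_j\}\ge\max\{P_j,Q_j\}+\Theta_j-\Theta_* .
\end{gather}
\end{lemma}

\begin{proof}
Define one pair adapted to each endpoint:
\begin{alignat*}{2}
P'_j&\coloneqq\tfrac{b_0}{1+\alpha}\,j+s[0,j]-(\Theta_j-\Theta_0),\qquad& Q'_j&\coloneqq b_0j-s[0,j],\\
Q''_j&\coloneqq\tfrac{a_0}{1+\alpha}(n-j)+u[j,n]-(\Theta_j-\Theta_n),\qquad& P''_j&\coloneqq a_0(n-j)-u[j,n].
\end{alignat*}
By \eqref{e.angle1} and the goodness of the endpoints,
\begin{equation}\label{e.chain}
\Theta_j-\Theta_0\le s[0,j]\le\sigma^sj,\qquad \Theta_j-\Theta_n\le u[j,n]\le\sigma^u(n-j).
\end{equation}
So the four sequences are nonnegative. The first pair vanishes at $0$ and the second at $n$.

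Both pairs satisfy \eqref{e.expand}. Indeed, $\Delta P''_j=u_j-a_0$ and $\Delta Q'_j=b_0-s_j$, while \eqref{e.angle2} gives
\[
\Delta P'_j\ge\tfrac{b_0}{1+\alpha}+u_j-a,\qquad \Delta Q''_j\le-\tfrac{a_0}{1+\alpha}-s_j+b .
\]
A direct computation shows that
\begin{align*}
(1+\alpha)Q'_j-P'_j-(\Theta_j-\Theta_0)&=(2+\alpha)\big(\sigma^sj-s[0,j]\big),\\
(1+\alpha)P'_j-Q'_j-(\Theta_j-\Theta_0)&=(2+\alpha)\big(s[0,j]-(\Theta_j-\Theta_0)\big).
\end{align*}
By \eqref{e.chain} both quantities are nonnegative. The second pair satisfies the symmetric identities. Since $\Theta_0,\Theta_n\le\Theta_*$, each pair satisfies
\[
(1+\alpha)P_j\ge Q_j+\Theta_j-\Theta_*,\qquad (1+\alpha)Q_j\ge P_j+\Theta_j-\Theta_* .
\]
These two inequalities and \eqref{e.expand} pass to $P\coloneqq\min\{P',P''\}$ and $Q\coloneqq\min\{Q',Q''\}$. They imply \eqref{e.shape}.
\end{proof}

For $\delta>0$, give $T_{x_j}M=E^u_j\oplus E^s_j$ the \emph{box norm}
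\[
\|v\|_j\coloneqq\delta^{-1}\max\big\{e^{P_j}|v^u|,\ e^{Q_j}|v^s|\big\}.
\]
By \eqref{e.norms} and \eqref{e.expand}, in box norms $Dg$ expands $E^u_j$ by at least $e^c$ and contracts $E^s_j$ by at least $e^{-c}$.

Let $G_j\coloneqq\exp_{x_{j+1}}^{-1}\circ g\circ\exp_{x_j}$. If $\|v\|_j\le1$, then $|v|\le2\delta e^{-\min\{P_j,Q_j\}}$, and $DG_j(v)-DG_j(0)$ has Riemannian norm at most $C|v|^\alpha$. The increments of $P$, $Q$, $\Theta$ are bounded. So, in box norms,
\begin{equation}\label{e.nonlinear}
\|DG_j(v)-DG_j(0)\|\le C'\delta^\alpha e^{\max\{P_j,Q_j\}+\Theta_j-(1+\alpha)\min\{P_j,Q_j\}}\le C'\delta^\alpha e^{\Theta_*}.
\end{equation}
Fix $\delta$ so small that the exponential charts are defined on the unit boxes and the last quantity is at most $\eta/2$.

\subsection{Closing up}

We recall the standard shadowing lemma for sequences of hyperbolic maps.

\begin{lemma}\label{l.sequence}
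For $i\in\Z$, let $V_i=V_i^u\oplus V_i^s$ be a $d$-dimensional space, with $\dim V_i^u=k$, whose norm is the maximum of norms on the two factors. Let $L_i=L_i^u\oplus L_i^s\colon V_i\to V_{i+1}$ be isomorphisms with $\|(L_i^u)^{-1}\|,\|L_i^s\|\le e^{-c}$. Let $F_i$ be a $C^1$ embedding of the closed unit ball of $V_i$ into $V_{i+1}$, with $\|F_i(0)\|\le\eta$ and $\|DF_i-L_i\|\le\eta$. Then:
\begin{enumerate}
\item There is a unique sequence $(v_i)$ in the unit balls with $F_i(v_i)=v_{i+1}$. If the data are changed only for $|i|>m$, then $v_0$ changes by at most $2(e^{-c}+\eta)^m$.
\item Along this sequence, $(DF_i)$ has a hyperbolic splitting, whose unstable spaces are graphs over $V_i^u$ of slope at most $1$.
\item Identify these spaces with $V_i^u$ by projection. Then the Jacobian of $DF_i$ on them is at most $(1+\eta)^k|\det L^u_i|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F_i=L_i+R_i$. The orbit equation is equivalent to
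\[
v_i^s=L^s_{i-1}v^s_{i-1}+R^s_{i-1}(v_{i-1}),\qquad v_i^u=(L_i^u)^{-1}\big(v^u_{i+1}-R^u_i(v_i)\big).
\]
The right-hand sides define a self-map of the product of the unit balls, with Lipschitz constant $e^{-c}+\eta<1$. Its $i$th component depends only on $v_{i-1},v_i,v_{i+1}$. This gives (1).

Since $e^c-\eta>1>e^{-c}+\eta$, the cone $\{\|w^s\|\le\|w^u\|\}$ is mapped strictly into the next one and is expanded. The complementary cone is expanded by the inverse. The cone criterion gives (2).

The induced map on $V^u_i$ differs from $L_i^u$ by at most $\eta$. So it has the form $L_i^u(\Id+B)$ with $\|B\|\le\eta$, which gives (3).
\end{proof}

\begin{lemma}\label{l.closing}
There is $C_*$ such that every good segment $x_m,\dots,x_n$ satisfies
\[
u[m,n]\le(\omega^u+d\eta)(n-m+C_*),\qquad s[m,n]\le(\omega^s+d\eta)(n-m+C_*).
\]
\end{lemma}

\begin{proof}
By symmetry, it suffices to prove the first inequality. Say that two good points are \emph{$\rho$-close} if the triples $(x,E^u,E^s)$ are within distance $\rho$ in the corresponding compact bundle over $M$. A \emph{chain} is a bi-infinite sequence of good segments in which the last point of each is $2\rho$-close to the first point of the next.

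\smallskip\noindent\emph{Chains are shadowed.}
Discard the last point of each segment of a chain, and let the $V_i$ be the tangent spaces at the remaining points, with their box norms. Inside a segment, take $F_i=G_j$ and $L_i=DG_j(0)$.

Now consider a junction, where a segment ending with the points $x',y$ is followed by a segment starting at $z$. Take
\[
F_i=\exp_z^{-1}\circ g\circ\exp_{x'},\qquad L_i=I\circ Dg(x'),
\]
where $I\colon T_yM\to T_zM$ maps $E^u$ to $E^u$ and $E^s$ to $E^s$ isometrically. The angles at $y$ and $z$ are bounded below, so $I$ can be chosen uniformly close to parallel transport when $\rho$ is small. Since $P=Q=0$ at endpoints, $I$ is an isometry of box norms. Moreover, the box norms at $x'$, $y$, $z$ are uniformly equivalent to $\delta^{-1}|\cdot|$.

In view of \eqref{e.nonlinear}, we can therefore fix $\rho>0$ such that every chain satisfies the hypotheses of Lemma~\ref{l.sequence}. The lemma gives a true $g$-orbit, which we say \emph{shadows} the chain.

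\smallskip\noindent\emph{A loop through $p$.}
Choose a finite set $Z$ of good points such that every good point is $\rho$-close to an element of $Z$. Then choose $t\ge1$ such that, for all $z\in Z$, the points $g^{\pm t}z$ are good and $\rho$-close to $p$.

Given the good segment $x_m,\dots,x_n$, pick $z,z'\in Z$ that are $\rho$-close to $x_m$ and $x_n$, respectively. Let $W$ be the list of three good segments
\[
(g^{-t}z,\dots,z),\qquad (x_m,\dots,x_n),\qquad (z',\dots,g^tz').
\]
Repeating $W$ periodically gives a chain. By uniqueness, it is shadowed by a periodic orbit $O$, whose period divides $\ell\coloneqq n-m+2t$. By Lemma~\ref{l.sequence}(2), $O$ is hyperbolic with unstable dimension $k$.

We claim that $O\subset H$. Consider the chain made of $r$ copies of $W$, preceded and followed by infinitely many copies of the segment $(p,p)$. By Lemma~\ref{l.sequence}(1), its shadowing orbit converges to $p$ in both time directions. By (2), it is a transverse homoclinic orbit or $p$ itself. By (1) again, these orbits accumulate on $O$ as $r\to\infty$. This proves the claim.

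\smallskip\noindent\emph{Comparing exponents.}
Deficits are nonnegative, so the sum of $\log|\det L^u_i|$ over one copy of $W$ is at most $U\ell-u[m,n]$. By \eqref{e.lower} and Lemma~\ref{l.sequence}(3),
\[
(U-\omega^u)\,\ell\le\Sigma^+_k(O)\,\ell\le U\ell-u[m,n]+k\eta\,\ell .
\]
This is the desired inequality, with $C_*=2t$.
\end{proof}

\subsection{The final count}

Let $m<n$ be consecutive good times of an orbit, and put $\ell\coloneqq n-m$. Lemma~\ref{l.Pliss} provides two subsets of $[m,n]$, an interval with $\ell+1$ elements. By Lemma~\ref{l.closing} and \eqref{e.gamma}, their intersection has at least
\[
\ell-1-\frac{u[m,n]}{\sigma^u}-\frac{s[m,n]}{\sigma^s}\ge\gamma\ell-1-C_*
\]
elements. These times lie strictly between $m$ and $n$ and are both $u$-good and $s$-good. They are not good, so $\Theta>\Theta_*$ at each of them. By Lemma~\ref{l.isolated} they are more than $T$ apart, so there are at most $\ell/T+1\le\gamma\ell/2+1$ of them. Therefore
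\[
\ell\le\ell_*\coloneqq2(C_*+2)/\gamma .
\]

Every orbit has good times arbitrarily far in both directions, so the gaps between them are at most $\ell_*$ throughout. It follows that $\Theta$ is uniformly bounded. It also follows, using \eqref{e.norms}, that for all $j$ and all $t\ge0$,
\[
\|Dg^{-t}|_{E^u_j}\|\le e^{\sigma^u\ell_*}e^{-(a-\sigma^u)t},\qquad
\|Dg^{t}|_{E^s_j}\|\le e^{\sigma^s\ell_*}e^{-(b-\sigma^s)t}.
\]
These uniform estimates hold on a dense invariant subset of $H$, so they define a hyperbolic splitting on $H$. Theorem~\ref{t.finite} is proved. \qed

\section{Conjugating an angle away}\label{s.angle}

\subsection{Summary}

Here we prove Theorem~\ref{t.angle}. Rotating the derivative at one point reduces the angle but loses expansion. We recover the loss very slowly along the forward orbit, so that the modified sequence of derivatives is conjugate to the original one. We then realize this linear conjugacy by a diffeomorphism.

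\subsection{The linear problem}

Write $x_j\coloneqq f^jx$. For $r\in[0,1]$, let $R_r$ be the rotation by the angle $r(\theta-\tau)$ that turns $E^u_x$ towards $E^s_x$.

\begin{lemma}\label{l.linear}
For every $\varepsilon>0$ there are smooth paths $A_j\colon[0,1]\to\SL(2,\R)$, $j\in\Z$, starting at $\Id$, all but finitely many of them constant, such that
\[
A_{j+1}(r)\,Df(x_j)\,A_j(r)^{-1}=C_j(r)\,Df(x_j),
\]
where $C_{-1}(r)=R_r$ and $\|C_j(r)-\Id\|<\varepsilon$ for $j\ne-1$. Moreover, the lines $A_0(1)E^u_x$ and $A_0(1)E^s_x$ make the angle $\tau$.
\end{lemma}

\begin{proof}
At each $x_j$, use a basis of unit vectors in $E^u$ and $E^s$, in this order. These bases are uniformly well conditioned, since the orbit lies in a hyperbolic set. At $x$, choose the vectors to make the angle $\theta$. The upper left entry of $R_r$ is then
\[
\beta_r\coloneqq\frac{\sin(\theta-r(\theta-\tau))}{\sin\theta}>0 .
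\]
So $R_r=X_rY_r^{-1}$, where $X_r$ is lower triangular with diagonal $(\beta_r,\beta_r^{-1})$ and $Y_r$ is upper triangular and unipotent. Both depend smoothly on $r$ and equal $\Id$ at $r=0$.

Let $D_j\coloneqq Df^j(x)$, and let $B_j(\beta)$ be the map with matrix $\mathrm{diag}(\beta,\beta^{-1})$ at $x_j$. By hyperbolicity, uniformly in $r$,
\[
D_jY_rD_j^{-1}\to\Id\quad(j\to-\infty),\qquad D_jX_rD_j^{-1}-B_j(\beta_r)\to0\quad(j\to+\infty).
\]
For a large integer $n$, put
\[
A_j(r)\coloneqq\begin{cases}
D_jY_rD_j^{-1}&\text{if }-n\le j<0,\\
D_jX_rD_j^{-1}&\text{if }0\le j<n,\\
B_j\big(\beta_r^{\,2-j/n}\big)&\text{if }n\le j\le2n,\\
\Id&\text{otherwise.}
\end{cases}
\]
Then $C_{-1}=X_rY_r^{-1}=R_r$. The only other factors that can differ from $\Id$ are
\[
C_{-n-1}=D_{-n}Y_rD_{-n}^{-1},\qquad C_{n-1}=B_n(\beta_r)\big(D_nX_rD_n^{-1}\big)^{-1},
\]
and $C_j=B_{j+1}(\beta_r^{-1/n})$ for $n\le j<2n$. All of these tend to $\Id$ uniformly as $n\to\infty$.

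Finally, $X_1E^s_x=E^s_x$ and $X_1E^u_x=R_1Y_1E^u_x=R_1E_x^u$. These lines make the angle $\tau$.
\end{proof}

\subsection{Nonlinear realization}

Fix a smooth function $\chi\colon\R\to[0,1]$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For $\delta>0$, define $r_\delta(\zeta)\coloneqq\chi(\delta\log|\zeta|)$ on $\R^2$, with $r_\delta(0)\coloneqq1$.

\begin{lemma}\label{l.isotopy}
Let $A\colon[0,1]\to\SL(2,\R)$ be a smooth path with $A(0)=\Id$. There are area-preserving $C^\infty$ diffeomorphisms $\phi_\delta$ of $\R^2$, equal to $A(1)$ near $0$ and to the identity for $|\zeta|\ge e^{-1/\delta}$, such that
\[
D\phi_\delta(\zeta)=A(r_\delta(\zeta))+O(\delta)\quad\text{uniformly in $\zeta$, as }\delta\to0 .
\]
\end{lemma}

\begin{proof}
Let $q_r$ be the quadratic form whose Hamiltonian vector field is $\zeta\mapsto\Xi(r)\zeta$, where $\Xi\coloneqq A'A^{-1}$. Let $\phi_\delta$ be the time-one map of the time-dependent Hamiltonian $r_\delta(\zeta)\,q_{t\,r_\delta(\zeta)}(\zeta)$.

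We have $|\zeta||Dr_\delta|+|\zeta|^2|D^2r_\delta|=O(\delta)$. So the vector field is $O(|\zeta|)$, and its derivative is $r_\delta\,\Xi(t\,r_\delta)+O(\delta)$. Along a trajectory, $\log|\zeta|$ varies by $O(1)$, hence $r_\delta$ varies by $O(\delta)$. For constant $r$, the equation $\dot Z=r\,\Xi(tr)Z$ has the solution $A(tr)$. Gronwall's inequality gives the estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.angle}]
Take paths $A_j$ from Lemma~\ref{l.linear}, with $\varepsilon\|Df\|_\infty<\eta/2$. For each of the finitely many nonconstant paths, let $\phi$ act near $x_j$ as the corresponding map of Lemma~\ref{l.isotopy}, centered at $x_j$. Let $\phi$ be the identity elsewhere. For small $\delta$, the supports are disjoint balls inside $V$, of diameter less than $\eta$. Since $\phi(x)=x$ and $D\phi(x)=A_0(1)$, property (1) holds.

For (2), we use the formula
\[
Dg(\phi z)=D\phi(fz)\,Df(z)\,D\phi(z)^{-1}.
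\]
If neither $z$ nor $fz$ lies in one of the balls, the right-hand side is $Df(z)$. Otherwise $z=x_j+\zeta$ and $fz=x_{j+1}+\zeta'$, where $j$ lies in a fixed finite range and $|\zeta|,|\zeta'|=O(e^{-1/\delta})$. Since $f$ is biLipschitz, $r_\delta(\zeta')=r_\delta(\zeta)+O(\delta)$. With $r\coloneqq r_\delta(\zeta)$, we get
\[
Dg(\phi z)=A_{j+1}(r)Df(x_j)A_j(r)^{-1}+o(1)=C_j(r)Df(z)+o(1)
\]
uniformly as $\delta\to0$. So (2) holds for small $\delta$, with $R(z)=R_r$ if $j=-1$ and $R(z)=\Id$ otherwise.
\end{proof}

\begin{remark}\label{r.shift}
The construction also applies to cocycles over the full $2$-shift $\sigma$, starting from the constant cocycle $\mathrm{diag}(e^{\lambda_0},e^{-\lambda_0})$ with any $\lambda_0>0$. At each step, replace the current cocycle $\cA$ by $(\Psi\circ\sigma)\cA\Psi^{-1}$. Here $\Psi$ equals the matrix $A_j(1)$ of Lemma~\ref{l.linear} on a small cylinder around $x_j$, and equals $\Id$ elsewhere. The estimates in the proof of Theorem~\ref{t.C1} are unchanged. The limit is a continuous $\SL(2,\R)$-cocycle which is monochromatic with exponent $\lambda_0$ and is not uniformly hyperbolic, as requested in \cite[Question~5.4]{Bochi}.
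\end{remark}

\section{The borderline horseshoe}\label{s.example}

We prove Theorem~\ref{t.sharp} by means of a horseshoe that contains a heteroclinic tangency of order $1+\alpha$.

\subsection{Definition of the map}

Let $\nu\coloneqq\alpha/(1+\alpha)$. Fix $N$ with $N^{\nu/2}\ge40$, and let $\kappa\coloneqq(N/10)^{1+\alpha}$. The unit square contains the three disjoint vertical strips
\[
R_+\coloneqq\{x\le\tfrac1N\},\qquad R_0\coloneqq\{\kappa|x-\tfrac12|^{1+\alpha}\le2\},\qquad R_-\coloneqq\{x\ge1-\tfrac1N\}.
\]
On $R_0$ we have $|x-\frac12|\le20/N$. On neighborhoods of these strips, define
\begin{alignat*}{2}
f(x,y)&\coloneqq(Nx,\ 1-y/N)&&\text{near }R_+,\\
f(\tfrac12+t,y)&\coloneqq(\kappa|t|^{1+\alpha}-y,\ \tfrac12-t)\qquad&&\text{near }R_0,\\
f(x,y)&\coloneqq(N(1-x),\ y/N)&&\text{near }R_- .
\end{alignat*}
Each formula has Jacobian $-1$. From top to bottom, the images are a horizontal strip, a folded band opening to the right, and another horizontal strip.

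Extend $f$ to an embedding of $D\coloneqq[-2,3]\times[0,1]$ into itself, in the usual zigzag pattern of a horseshoe. The two gaps between the strips go to U-turns in $\{x>1\}$. The two ends $\{x<0\}$ and $\{x>1\}$ of $D$ go into $\{x<0\}$. Then extend $f$ to a diffeomorphism of the sphere. The extensions can be taken $C^\infty$ away from the line $t=0$ near $R_0$, so $f$ has the required regularity.

Let $H$ be the homoclinic class of the fixed point $p\coloneqq(\frac N{N+1},0)\in R_-$. Its unstable manifold lies in $D$, and an orbit of $D$ that leaves the unit square ends up trapped in $\{x<0\}$. So every orbit of $H$ stays in $R_+\cup R_0\cup R_-$. In particular, $\lambda_2=-\lambda_1$ on $H$.

\subsection{The class is not hyperbolic}

The bottom edge of the square lies in $W^u(p)$ and contains $q\coloneqq(\frac12,0)$. The derivative sends the horizontal direction at $q$ to the vertical direction at $f(q)=(0,\frac12)$, and the forward orbit of $f(q)$ stays in $R_+$. So the horizontal vector at $q$ is contracted in both time directions.

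It remains to see that $q\in H$. The arc $\{(\frac12+t,0):t>0,\ \kappa t^{1+\alpha}\le N^{-n}\}$ is mapped by $f^{n+1}$ to a curve without vertical tangents that runs across the square. This curve meets the vertical local stable manifold of $p$ transversally. As $n\to\infty$, we obtain transverse homoclinic points converging to $q$.

\subsection{The exponents}

At a point of $R_0\cap H$ with image $(x',y')$, the derivative is
\[
\begin{pmatrix}\pm w&-1\\-1&0\end{pmatrix},\qquad w=(1+\alpha)\kappa|t|^\alpha=(1+\alpha)\frac N{10}(x'+y)^\nu\le\frac N3 .
\]
Thus $\|Df\|\le N$ on $H$, and $\sup\lambda_1=\log N$. This value is attained by every ergodic measure that does not charge $R_0$.

For any other ergodic measure, a typical orbit visits $R_0$ infinitely often in both directions. Let $\ell_i$ be the number of iterates strictly between the $i$th visit and the next one. Suppose that the $i$th visit is immediately preceded by exactly $m_i$ iterates in $R_-$, and immediately followed by exactly $n_i$ iterates in $R_+$. Then
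\[
n_i+m_{i+1}\le\ell_i .
\]
At the $i$th visit we have $y\ge\frac14N^{-m_i}$ and $x'\ge\frac14N^{-n_i}$. Hence the entry $w$ satisfies
\[
w_i\ge\tfrac N{20}N^{-\nu\min\{m_i,n_i\}}\ge\tfrac N{20}N^{-\nu(m_i+n_i)/2}.
\]

Suppose that a vector arrives at the $i$th visit with slope at most $N^{-\ell_{i-1}}$ in absolute value. This is at most $w_i/2$. So its horizontal component is multiplied by at least $w_i/2$, and its slope becomes at most $2/w_i\le N^{\ell_i}$. It therefore arrives at the next visit with slope at most $N^{-\ell_i}$.

By induction, and since $N/40\ge N^{1-\nu/2}$, a horizontal vector grows from the first visit to the $(I+1)$st by at least
\[
\prod_{i=1}^I\frac N{40}N^{\ell_i-\nu(m_i+n_i)/2}\ \ge\ N^{-\nu m_1/2}\prod_{i=1}^IN^{(1-\nu/2)(\ell_i+1)} .
\]
So $\lambda_1\ge(1-\frac\nu2)\log N$, that is,
\[
\frac{\inf\lambda_1}{\sup\lambda_1}\ge\frac{2+\alpha}{2+2\alpha}.
\]
If this inequality were strict, then \eqref{e.surface} would hold and $H$ would be hyperbolic by Theorem~\ref{t.main}. Equality follows, and Theorem~\ref{t.sharp} is proved. \qed

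\section{Questions}

Our constant is optimal for homoclinic classes, but the example of Section~\ref{s.example} does not preserve area globally. We have not determined the best constant in Corollary~\ref{c.surface}.

Some pinching is needed even for analytic maps, as the classical Kummer construction shows. Let $L\in\SL(2,\Z)$ be hyperbolic with exponent $\lambda$. In $\T^2/\{\pm\Id\}$, replace each of the four cone points by a boundary circle, using the coordinates $I=\varrho^2/2$ and $\varphi\bmod\pi$, where $(\varrho,\varphi)$ are polar coordinates. Then double the surface along its boundary. The map $L$ induces an analytic area-preserving diffeomorphism of a surface of genus $3$, with positive metric entropy. Its ergodic measures have top exponent $2\lambda$ on the circles and $\lambda$ elsewhere. So for smooth maps the best constant lies between $1/2$ and $3/4$.

\begin{question}
Let $f$ be a $C^\infty$ area-preserving diffeomorphism of a closed connected surface with $\inf\lambda_1>\frac12\sup\lambda_1$. Is $f$ Anosov?
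\end{question}

We have treated only discrete time. For geodesic flows, which form a much more rigid class, a smaller constant may suffice.

\begin{question}
What is the weakest pinching of the Lyapunov exponents of a geodesic flow that forces the flow to be Anosov?
\end{question}

\begin{thebibliography}{99}

\bibitem{AAS} J.~F. Alves, V.~Ara\'ujo, B.~Saussol, \emph{On the uniform hyperbolicity of some nonuniformly hyperbolic systems}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem{Bochi} J.~Bochi, \emph{Monochromatic nonuniform hyperbolicity}, arXiv:2408.03878, version of September 2025.

\bibitem{BV} J.~Bochi, M.~Viana, \emph{Lyapunov exponents: how frequently are dynamical systems hyperbolic?}, in Modern dynamical systems and applications, Cambridge Univ. Press, 2004.

\bibitem{BCW} C.~Bonatti, S.~Crovisier, A.~Wilkinson, \emph{The $C^1$ generic diffeomorphism has trivial centralizer}, Publ. Math. IH\'ES 109 (2009).

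\bibitem{BCS1} J.~Buzzi, S.~Crovisier, O.~Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).

\bibitem{BCS2} J.~Buzzi, S.~Crovisier, O.~Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, preprint, 2025.

\bibitem{Cao} Y.~Cao, \emph{Non-zero Lyapunov exponents and uniform hyperbolicity}, Nonlinearity 16 (2003).

\bibitem{CLR} Y.~Cao, S.~Luzzatto, I.~Rios, \emph{Some non-hyperbolic systems with strictly non-zero Lyapunov exponents for all invariant measures: horseshoes with internal tangencies}, Discrete Contin. Dyn. Syst. 15 (2006).

\bibitem{CCGWY} C.~Cheng, S.~Crovisier, S.~Gan, X.~Wang, D.~Yang, \emph{Hyperbolicity versus non-hyperbolic ergodic measures inside homoclinic classes}, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem{CP} S.~Crovisier, E.~Pujals, \emph{Strongly dissipative surface diffeomorphisms}, Comment. Math. Helv. 93 (2018).

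\bibitem{DWG} J.~DeWitt, A.~Gogolev, \emph{Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms}, Geom. Funct. Anal. 34 (2024).

\bibitem{Gan} S.~Gan, \emph{A generalized shadowing lemma}, Discrete Contin. Dyn. Syst. 8 (2002).

\bibitem{Gogolev} A.~Gogolev, \emph{Diffeomorphisms H\"older conjugate to Anosov diffeomorphisms}, Ergodic Theory Dynam. Systems 30 (2010).

\bibitem{Gourmelon} N.~Gourmelon, \emph{A Franks' lemma that preserves invariant manifolds}, Ergodic Theory Dynam. Systems 36 (2016).

\bibitem{Guy} M.~Guysinsky, work on the Liv\v sic theorem for $2\times2$ matrix cocycles, as reported in \cite[Theorem~1.2]{Bochi}.

\bibitem{KS} B.~Kalinin, V.~Sadovskaya, \emph{Periodic data rigidity for cocycles and hyperbolic automorphisms}, arXiv:2604.13401.

\bibitem{Katok} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

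\bibitem{dlL} R.~de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992).

\bibitem{Morris} I.~D. Morris, \emph{Mather sets for sequences of matrices and applications to the study of joint spectral radii}, Proc. Lond. Math. Soc. 107 (2013).

\bibitem{WS} Z.~Wang, W.~Sun, \emph{Lyapunov exponents of hyperbolic measures and hyperbolic periodic orbits}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem{Wang} Z.~J. Wang, \emph{Global periodic-data rigidity for irreducible toral automorphisms}, arXiv:2606.29603.

\bibitem{Xia} Z.~Xia, \emph{Hyperbolic invariant sets with positive measures}, Discrete Contin. Dyn. Syst. 15 (2006).

\end{thebibliography}

\end{document}
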